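\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Global regularity for generalized Yang--Mills theory\\ and Chern--Simons sigma models in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anco's $SU(2)$ generalization of three-dimensional Yang--Mills theory is shown to have a global smooth solution for all smooth initial data, with no assumption of size, decay or symmetry. Unlike Yang--Mills theory in this dimension, the generalization is energy critical. The result is a case of a threshold theorem for Chern--Simons gauged sigma models: a singularity can form only if a harmonic sphere bubbles off. In particular, the Chern--Simons $O(3)$ model is globally regular below energy $4\pi$. The main analytic step is an a priori bound for energy dispersed wave maps with large energy and a forcing term.
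\end{abstract}

\section{Introduction}

Whether smooth fields remain smooth is the first dynamical question to ask of a new gauge theory. For Yang--Mills theory it was answered in three spacetime dimensions by Ginibre and Velo \cite{GV}, and in four by Eardley and Moncrief \cite{EM}. Anco \cite{Anco} constructed a generalization of the three-dimensional theory with a nonlinear gauge symmetry, and asked what geometry lies behind it. Its $SU(2)$ case turns out to be an $SL(2,\mathbb C)$ Chern--Simons field coupled to a map into hyperbolic space. It is thus one of the Manin gauge theories of Arvanitakis and Kanakaris \cite{AK}, a class that also contains the ``third way'' theory \cite{AST}. This geometry makes the Cauchy problem much harder than for Yang--Mills fields, since at short distances the equations reduce to wave maps, whose energy is scale invariant.

Wave maps in this dimension are regular for small energy by the work of Tao \cite{Tao} and Tataru \cite{Tat}. For large energy, Sterbenz and Tataru \cite{ST1,ST2} proved regularity below the least energy of a harmonic sphere, and hyperbolic targets were treated independently in \cite{Tao7,KS}. With a Chern--Simons field, global existence is known for a linear Higgs field \cite{SeT}, which is subcritical. For a curved target, as in the gauged $O(3)$ model \cite{GG}, the best results we know are the local existence theorems of Jin and Zhang \cite{JZ} and of Zhang and Zhou \cite{ZZ}.

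This paper proves the large data threshold theorem for the gauged models. The $SU(2)$ case is stated in Sec.~\ref{su2} and the general case in Sec.~\ref{ext}. The proof occupies Secs.~\ref{vertex} and \ref{conc}, and open questions are discussed in Sec.~\ref{disc}. The division of the proof into an energy dispersed estimate and a concentration argument comes from \cite{ST1,ST2}. The estimate of \cite{ST1} does not apply directly, because the gauge field enters as a forcing term at all frequencies. The appendices prove a forced version of it.

\section{SU(2) gauge theory}\label{su2}

\subsection{Formulation}

We work on Minkowski space $\R^{1+2}$, with signature $(-++)$ and $\epsilon^{012}=1$. The Killing metric $(\ ,\ )$ of $\mathfrak{su}(2)$ is normalized so that the bracket is the cross product. Fix $v\ne0$ in $\mathfrak{su}(2)$. The field equations of \cite{Anco} for the $\mathfrak{su}(2)$-valued potential $A_\mu$ and field strength $K_\mu$ are
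\begin{align}
\epsilon^{\mu\nu\sigma}\big(\p_\nu A_\sigma+\tfrac12[A_\nu,A_\sigma]-[K_\nu,[A_\sigma,v]]\big)&=K^\mu,\label{a1}\\
\epsilon^{\mu\nu\sigma}\big(\p_\nu K_\sigma+[A_\nu,K_\sigma]+\tfrac12[[K_\nu,K_\sigma],v]\big)&=0.\label{a2}
\end{align}
In \cite{Anco}, Eq.~\eqref{a1} is solved for $K_\mu$, which requires a determinant to be nonzero. We keep both fields as unknowns and impose no such restriction.

\subsection{Gauge covariant formulation}

Put $A'_\mu=A_\mu+[K_\mu,v]$, and let $F_{\mu\nu}$ be the curvature of the $\mathfrak{sl}(2,\mathbb C)$ connection $\A_\mu=A'_\mu+i|v|K_\mu$. Then \eqref{a1} and \eqref{a2} are equivalent to
\begin{equation}\label{manin}
\tfrac12\epsilon^{\mu\nu\sigma}F_{\nu\sigma}=K^\mu .
\end{equation}
Indeed, the imaginary part of \eqref{manin} is \eqref{a2}, by the Jacobi identity. Given \eqref{a2}, the real part becomes \eqref{a1} through the cross product identity
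\[
[[K_\nu,v],[K_\sigma,v]]-[[[K_\nu,K_\sigma],v],v]=|v|^2[K_\nu,K_\sigma].
\]
The nonlinear gauge symmetry of \cite{Anco} becomes the ordinary $SU(2)$ gauge symmetry of $(A',K)$. Equation \eqref{manin} is the ``imaginary third way'' theory of \cite{AK}, and the change of variables is one of the twists described there.

\begin{theorem}\label{t1}
Let $A'_1,A'_2,K_0,K_1,K_2$ be smooth on $\R^2$ and satisfy the constraint $F_{12}=K^0$. Then \eqref{a1} and \eqref{a2} have a smooth solution on all of $\R^{1+2}$ with these initial data, unique up to gauge symmetry.
\end{theorem}

\section{Extension to other gauge groups}\label{ext}

\subsection{Formulation}

Let $G$ be a connected matrix Lie group with a nondegenerate invariant symmetric form $\kappa$ on its Lie algebra. Let $G$ act by isometries on a connected Riemannian manifold $M$. We assume one of the following:
\begin{enumerate}
\item[(i)] $G$ and $M$ are compact;
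\item[(ii)] $G$ is noncompact semisimple and $M$ is its Riemannian symmetric space.
\end{enumerate}
In both cases $M$ covers a compact manifold $\bar M$ \cite{Bor}, which we embed isometrically in $\R^d$. Write $\xi\cdot\phi$ for the Killing field of a Lie algebra element $\xi$, and let $V\ge0$ be a smooth invariant function on $M$. For a connection $\A$ and a map $\phi$ into $M$, put $D_\mu\phi=\p_\mu\phi+\A_\mu\cdot\phi$, and define the current by $\kappa(J_\mu,\xi)=\langle\xi\cdot\phi,D_\mu\phi\rangle$. The Chern--Simons gauged sigma model is
\begin{equation}\label{model}
D^\mu D_\mu\phi=\lambda^2\nabla V(\phi),\qquad \tfrac12\epsilon^{\mu\nu\sigma}F_{\nu\sigma}=\lambda J^\mu ,
\end{equation}
with $\lambda>0$. Magnifying a region of size $r$ to unit size replaces $\lambda$ by $r\lambda$. Initial data consist of $(\phi,D_0\phi,\A_1,\A_2)$ subject to $F_{12}=\lambda J^0$. The energy density is $e=\frac12\sum_\mu|D_\mu\phi|^2+\lambda^2V$.

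\begin{theorem}\label{t2}
Smooth initial data for \eqref{model} have a smooth solution on all of $\R^{1+2}$, unique up to gauge, in each of the following cases:
\begin{enumerate}
\item[(a)] there is no nonconstant harmonic map $S^2\to M$;
\item[(b)] $\int e\,dx$ is less than the energy $\frac12\int|\nabla u|^2$ of every nonconstant harmonic map $u:S^2\to M$.
\end{enumerate}
\end{theorem}

Case (a) includes every target of nonpositive curvature. Case (b) includes the gauged $O(3)$ model below energy $4\pi$, and the third way theory, in which $H\times H$ acts on a compact group $H$.

To deduce Theorem \ref{t1}, take $G=SL(2,\mathbb C)$, $M=G/SU(2)$, $V=0$, $\lambda=1$ and $\kappa=|v|^{-1}\operatorname{Im}(\ ,\ )$. Scale the metric so that $i|v|\xi\cdot o$ has length $|\xi|$ for $\xi\in\mathfrak{su}(2)$, where $o$ is the base point. Any smooth $\phi$ can be gauged to the constant $o$, and then $J_\mu=K_\mu$. The second equation in \eqref{model} is now \eqref{manin}, and the first is its Bianchi identity.

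\subsection{Features}

The energy-momentum tensor
\[
T_{\mu\nu}=\langle D_\mu\phi,D_\nu\phi\rangle-\eta_{\mu\nu}\big(\tfrac12\langle D^\sigma\phi,D_\sigma\phi\rangle+\lambda^2V\big)
\]
satisfies the dominant energy condition. It is conserved, since $\p^\mu T_{\mu\nu}=\kappa(J^\mu,F_{\mu\nu})=0$.

In the gauge $\A_0=0$, Eqs.~\eqref{model} give a semilinear symmetric hyperbolic system for $(\phi,D_\mu\phi,\A_i)$ with unit propagation speed, and the constraints propagate. Smooth data therefore have a unique maximal smooth solution on a domain $T_-(x)<t<T_+(x)$, where each of $T_\pm$ is infinite or $1$-Lipschitz. A solution which is trivial outside a compact set continues as long as
\begin{equation}\label{cont}
\int\n{D\phi(t)}_{L^\infty}^2\,dt<\infty .
\end{equation}
Indeed, \eqref{cont} bounds $\phi$ and $\A_i$, and the nonlinearity is at most quadratic in $D\phi$, so the usual tame $H^s$ estimates close.

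\section{Regularity at the vertex of a light cone}\label{vertex}

Write $\p=(\p_t,\nabla)$ and $Q(u,v)=\p^\mu u\,\p_\mu v$. Let $u_k=P_ku$ be the Littlewood--Paley piece at spatial frequency $2^k$, and let $\Gamma$ be the second fundamental form of $\bar M$. The spaces $S$ and $N$ are recalled in Appendix \ref{spaces}, and the following theorem is proved in Appendix \ref{forced}.

\begin{theorem}\label{t3}
For each $E$ there are $\varepsilon,C>0$ with the following property. Let $I\ni t_0$ be a compact interval. Let $\Phi:I\times\R^2\to\bar M$ be smooth and constant outside a compact set, with $\n{\p\Phi}_{L^\infty L^2}^2\le E$ and
\begin{equation}\label{fwm}
\Box\Phi^a+\Gamma^a_{bc}(\Phi)Q(\Phi^b,\Phi^c)=f^a .
\end{equation}
Put $\n f_*=\n f_N+\sup_k2^{-k/2}\n{f_k}_{L^2L^2}$. If $\sup_k2^{-k}\n{\p\Phi_k}_{L^\infty}+\n f_*\le\varepsilon$, then for $s=0,1$,
\[
\sum_k4^{sk}\n{\Phi_k}_S^2\le C\sum_k4^{sk}\big(\n{\p\Phi_k(t_0)}_{L^2}^2+\n{f_k}_N^2\big).
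\]
\end{theorem}

From now on we solve \eqref{model} backward in time. This is enough, since time reflection only changes the sign of $\kappa$. Let $B_r$ be the disc of radius $r$, and put $\mathcal E(t)=\int_{B_t}e(t)$ and $L=\p_t+\p_r$. Let $D_\perp$ be the covariant derivative along the unit angular vector.

\begin{proposition}\label{p4}
For each $E$ there is $\eta>0$ with the following property. Let $\lambda\le\eta$, and let a solution of \eqref{model} be smooth on the cone $\{0<t\le1,\ |x|\le t\}$, with smooth data of energy at most $E$ on $\{1\}\times B_9$. Suppose that for $0<t\le1$,
\begin{equation}\label{out}
\int_{B_9\setminus B_1}e(1)+\mathcal E(1)-\mathcal E(t)+\int_{B_{(1-\eta)t}}e(t)+\int_{B_t}\big(|D_L\phi|^2+|D_\perp\phi|^2\big)\le\eta .
\end{equation}
Then the solution extends smoothly to a neighborhood of the vertex.

Moreover, in a suitable gauge on the cone, $\n\A_{L^\infty L^6}+\n{D\phi-\p\phi}_{L^\infty L^2}\ls_E\lambda$, and the distance from $\phi$ to a fixed point $o\in M$ is $O_E(1)$ in $L^\infty L^2$. The projection $\Phi$ of $\phi$ to $\bar M$ extends to a solution of \eqref{fwm} on $[0,1]\times\R^2$, constant outside $B_7$, with $\n\Phi_S\ls_E1$ and $\n f_*\ls_E\lambda$.
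\end{proposition}

\begin{proof}
Constants may depend on $E$. Put $\rho=\operatorname{dist}(\phi,o)$. The letter $h$ stands for any function of $\phi$ whose derivatives of each order are $O(e^{C\rho})$. Components of Killing fields are of this kind. Since $G$ acts by isometries,
\begin{equation}\label{rho}
|\nabla\rho|\le|D\phi|+C(|\A_1|+|\A_2|).
\end{equation}
By Trudinger's inequality, a local $H^1$ bound for $\rho$ bounds $h$ locally in every $L^p$, $p<\infty$.

\step{Step 1: the initial gauge.} At $t=1$ there is a gauge on $B_8$ with $\p_i\A_i=0$, $\n{\A_i}_{W^{1,3/2}}\ls\lambda$ and $\n\rho_{H^1}\ls1$. In case (i) this is Uhlenbeck's theorem \cite{Uhl}.

In case (ii) we run her continuity argument along the dilations $x\mapsto sx$, $0\le s\le1$, with two bounds: $\n{\A_i}_{W^{1,3/2}}\le\lambda^{1/2}$, and the mean of $\rho$ is at most $R=R(E)$. Suppose these hold with doubled constants, in a Coulomb gauge with zero normal component on the boundary. Then \eqref{rho} and $F_{12}=\lambda hD_0\phi$ give $\n{F_{12}}_{L^{3/2}}\ls_R\lambda$. Hence $\n{\A_i}_{W^{1,3/2}}\ls_R\lambda$ and $\n{\nabla\phi}_{L^2}\le\sqrt{2E}+1$. If $R$ is large, Poincar\'e's inequality gives a point at mean distance at most $R/2$ from $\phi$. Moving this point to $o$ by a constant gauge transformation, of size $O_R(1)$, improves both bounds. Openness follows from the implicit function theorem. Closedness follows as in \cite{Uhl}, since the action is proper and the two bounds keep the gauge transformations bounded.

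\step{Step 2: localization.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{3/2}$ and supported in $B_2$. Replace $\A_i(1)$ by $\chi\A_i(1)$, and cut off $D_0\phi(1)$ between $B_2$ and $B_3$. Some circle in $B_4\setminus B_3$ is mapped by $\phi(1)$ to a loop of length $O(\eta^{1/2})$. Contracting this loop, we extend $\phi(1)|_{B_3}$ smoothly so that it is constant outside $B_5$. The new data have energy $O(\eta)$ outside $B_1$. Evolve them by
\begin{equation}\label{loc}
D^\mu D_\mu\phi=\lambda^2\chi\nabla V,\qquad F_{01}=\lambda\chi J_2,\qquad F_{02}=-\lambda\chi J_1 ,
\end{equation}
without imposing a constraint on $F_{12}$.

The local theory of Sec.~\ref{ext} applies to \eqref{loc}. The identity $D_\mu J^\mu=0$ still holds, and the energy, with $\chi V$ in place of $V$, is conserved. The solution is trivial outside $B_7$ for $t\ge0$, and it solves \eqref{model} in the domain of dependence of $B_{3/2}$. By \eqref{out}, its energy outside the cone remains $O(\eta)$. It suffices to verify \eqref{cont} for this solution.

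\step{Step 3: the gauge and the dispersion bound.} Let $\chi_1$ equal $1$ on $B_3$ and be supported in $B_4$. We impose the gauge
\begin{equation}\label{gauge}
\A_0=-\chi_1\Delta^{-1}\p_iF_{0i}.
\end{equation}
This is an ordinary differential equation in $H^s$ for a gauge transformation equal to the identity at $t=1$. Its solution continues as long as $\A_0\in L^1L^\infty$. Put $\theta=\p_i\A_i$. Then $\Phi$ solves \eqref{fwm} with, schematically,
\begin{equation}\label{force}
f=h\A\p\Phi+h\theta+h\A\A+\lambda^2\chi h+\p_t(h\A_0),\qquad J=h\p\Phi+h\A .
\end{equation}
Assume on $I=[T,1]$, $T>0$, the bootstrap bound
\begin{equation}\label{boot}
\n{\A_i}_{L^\infty L^6}+\n f_*\le\lambda^{1/2}.
\end{equation}
We shall improve it to $O(\lambda)$. Since $\rho$ is a bounded constant outside $B_7$, Eq.~\eqref{rho} bounds $h$ in $L^\infty L^p(B_9)$. Hence $\n J_{L^\infty L^{3/2}}\ls1$, $\n{\A_0}_{L^\infty L^6}\ls\lambda$ and $\n{D\phi-\p\phi}_{L^\infty L^2}\ls\n\A_{L^\infty L^6}$.

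We claim that $2^{-k}|\p\Phi_k(t,x)|\to0$ uniformly as $\eta\to0$. By \eqref{out}, $\p\Phi(t)$ is small in $L^2$ outside the annulus $B_t\setminus B_{(1-\eta)t}$, and by Bernstein's inequality this part is negligible. If $2^kt\le\eta^{-1/2}$, the annulus contributes $O((2^k\eta t)^{1/2})$ by the Cauchy--Schwarz inequality.

If $2^kt>\eta^{-1/2}$, only the disc of radius $\eta^{-1/4}2^{-k}$ about $x$ matters, and we may assume that it meets the annulus. On this disc the radial direction is within $O(\eta^{1/4})$ of a fixed direction $\omega$. Thus $\p_{\omega^\perp}\Phi$ and $(\p_t+\p_\omega)\Phi$ are small in $L^2$ there. Frequencies within an angle $\vartheta$ of $\pm\omega$ contribute $O(\vartheta^{1/2})$ to $2^{-k}\nabla\Phi_k$, by Bernstein's inequality. The other frequencies are controlled by $\p_{\omega^\perp}\Phi$. This proves the claim, and Theorem \ref{t3} gives $\n\Phi_S\ls1$.

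\step{Step 4: the forcing term.} Fix a large $q$ and put $\alpha=1/(2q)$. For functions supported in $B_9$, we use the spaces $Z^0=L^2\cap B^{\alpha-1}_{\infty,\infty}$ and $Z^1=H^1\cap C^\alpha$. Then $L^3\subset Z^0$, and $\nabla\Delta^{-1}$ maps $Z^0$ locally into $Z^1$. Also $C^\alpha\cdot Z^0\subset Z^0$, since $\n{P_k(u_{\ge k-5}w)}_{L^\infty}\ls2^{k-\alpha k}\n u_{C^\alpha}\n w_{L^2}$.

By the Strichartz bound in (S2), $z(t)=2+\n{\p\Phi(t)}_{Z^0}$ is bounded in $L^q(I)$. The oscillation of $\rho$ at scale $z^{-1/\alpha}$ is $O(1)$, and $\rho$ is bounded in $H^1$. Hence $\rho\ls(\log z)^{1/2}$ and $\n h_{C^\alpha}\ls z^2$. Let $z^*$ denote any fixed power of $z$. The exponents that occur are independent of $q$, so we may assume $\n{z^*}_{L^2(I)}\ls1$.

From \eqref{gauge} and \eqref{force}, $\n J_{Z^0}\ls z^*$ and $\n{\A_0}_{Z^1}\ls\lambda z^*$. Put $\mathcal G=F_{12}-\lambda\chi J^0$. The gauge condition and the Bianchi identity give
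\begin{equation}\label{transport}
\begin{aligned}
\p_t\theta&=[\theta,\A_0]+[\A_i,\p_i\A_0]-[\Delta,\chi_1]\Delta^{-1}\p_iF_{0i},\\
\p_t\mathcal G&=[\mathcal G,\A_0]-\lambda J_i\p_i\chi,\\
\p_1\A_2-\p_2\A_1&=\mathcal G+\lambda\chi J^0-[\A_1,\A_2].
\end{aligned}
\end{equation}
By Step 1, $\theta(1)$ and $\mathcal G(1)$ are $O(\lambda)$ in $L^3$. The last equation gives $\n{\A_i}_{Z^1}\ls\n\theta_{Z^0}+\n{\mathcal G}_{Z^0}+\lambda z^*$. Gronwall's inequality then yields
\[
\n\theta_{Z^0}+\n{\mathcal G}_{Z^0}\ls\lambda,\qquad\n\A_{Z^1}\ls\lambda z^* .
\]
The div-curl estimate in $L^{3/2}$ yields $\n{\A_i}_{L^6}\ls\lambda$.

Every term of $f$ except $\p_tH$, where $H=h\A_0$, is now $O(\lambda)$ in $L^2L^2$ and compactly supported. Such terms are $O(\lambda)$ in $\n\cdot_*$. For the last term we use $D_0J_j-D_jJ_0=hD\phi D\phi+hF_{0j}$. It shows that $\chi\p_tJ_j=\p_j(\chi J_0)+r_j$, with $|r|\ls e^{C\rho}|D\phi|(1+|D\phi|+|\A|)$. Since $\p_iF_{0i}$ is the curl of $\lambda\chi J$, the gradient drops out:
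\begin{equation}\label{dtA}
\p_t\A_0=-\lambda\chi_1\Delta^{-1}(\p_1r_2-\p_2r_1).
\end{equation}
As $\n r_{L^1}\ls z^*$, we obtain $\n H_{L^2H^1}+\n{\p_tH}_{L^2L^{3/2}}\ls\lambda$. Hence $\n{\p_tH_k}_{L^2L^2}\ls\lambda\min(2^k,2^{k/3})$.

If $2^k|I|\le1$, we estimate $\p_tH_k$ in $L^1L^2\subset N$. Otherwise we extend $H_k$ in time by reflection and a cutoff. Time frequencies $\ls2^k$ are estimated in $L^1L^2$. The remaining ones have modulation $\gtrsim2^k$, so (S2) gives
\[
\n{\p_tH_k}_N\ls2^k\n{H_k}_{L^2L^2}+\lambda2^{-k/6}.
\]
Thus $\n f_*\ls\lambda$. A slight enlargement of $I$ preserves the bounds $O(\lambda)$, so \eqref{boot} holds on the whole interval of existence in $t>0$.

\step{Step 5: higher regularity.} Let $y(t)=C_0+\sup_{t\le t'\le1}\n{\p\Phi(t')}_{H^1}$, where $C_0$ depends on the smooth data. Then $\n{\p\Phi}_{L^4}\ls y^{1/2}$. By \eqref{gauge}, \eqref{force} and \eqref{dtA}, each of $J$, $\nabla\A_0$ and $\p_t\A_0$ is $O(z^*y^{1/2})$ in $L^4$ and $O(z^*y)$ in $H^1$. Gronwall's inequality in \eqref{transport} gives the same $L^4$ bound for $\theta$, $\mathcal G$ and $\nabla\A_i$, and then $\n\theta_{H^1}\ls y$. Hence $\n f_{H^1}\ls z^*y$.

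Theorem \ref{t3} with $s=1$ now gives $y(T)\ls C_0+\int_T^1z^*y\,dt$. So $y$ and $\sum4^k\n{\Phi_k}_S^2$ are bounded independently of $T$. The Strichartz bound then controls $\p\Phi$ in $L^qL^\infty$, and \eqref{cont} follows.
\end{proof}

\section{Concentration of energy}\label{conc}

We now prove Theorem \ref{t2}, adapting the argument of \cite{ST2}. Suppose $T_-$ is finite. Choose $x_0$ maximizing $T_-(x)-|x|/20$, and move $(T_-(x_0),x_0)$ to the origin. The solution is then smooth for $|x|<20t$ and $t$ small, but it does not extend past the origin.

Let $\mathcal E_0=\lim_{t\to0}\mathcal E(t)$, and let $\eta$ be the constant of Proposition \ref{p4} for $E=\mathcal E_0+1$. The energy on $B_{9t}$ at time $t$ is at most the energy on $B_{t_1+8t}$ at a later time $t_1$. Hence it also tends to $\mathcal E_0$. Under either hypothesis of Theorem \ref{t2}, there is no nonconstant harmonic sphere of energy at most $\mathcal E_0$. We deduce from this that, for every $\gamma<1$,
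\begin{equation}\label{decay}
\int_{B_{\gamma t}}e(t)+\int_{B_t}\big(|D_L\phi|^2+|D_\perp\phi|^2\big)\to0\qquad(t\to0).
\end{equation}
Proposition \ref{p4} then applies after rescaling, and gives a contradiction.

\subsection{Weighted energy}

Take any sequence $t_n\to0$ and rescale $t_n$ to $1$. Then $\lambda\to0$, and we may choose $\epsilon=\epsilon_n\to0$ with $\mathcal E(1)-\mathcal E_0\le\epsilon^{1/2}$. Put
\[
u_\pm=t+\epsilon\pm|x|,\qquad\sigma=(u_+u_-)^{1/2},\qquad\zeta=\sigma^{-1}\big((t+\epsilon)\p_t+x\cdot\nabla\big).
\]
A computation gives $\p^\mu(T_{\mu\nu}\zeta^\nu)=\sigma^{-1}(|D_\zeta\phi|^2-2\lambda^2V)$. We integrate over $\{\epsilon\le t\le1,\ |x|\le t\}$. The weight is $O(1)$ at $t=\epsilon$ and $O(\epsilon^{-1/2})$ on the lateral boundary, so
\begin{equation}\label{mor}
\int_{\{1\}\times B_1}T(\p_t,\zeta)+\iint\sigma^{-1}|D_\zeta\phi|^2\ls E .
\end{equation}
Since $T(\p_t,\zeta)\ge\frac14(u_+/u_-)^{1/2}(|D_L\phi|^2+|D_\perp\phi|^2)$, it suffices to show that the first term of \eqref{decay} tends to zero for every $\gamma$. Suppose instead that $\int_{B_\gamma}e(1)\ge c>0$ along the sequence.

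Let $\epsilon^{1/2}\le s\le1$ and let $\vartheta>0$ be small. Let $\psi(u_-)$ rise from $0$ to $1$, with $\psi'=\vartheta/u_-$, on the interval $e^{-1/\vartheta}(1-\gamma)s\le u_-\le(1-\gamma)s$. For large $n$, the multiplier $\psi\zeta$ gives
\[
\int_{t=1}\psi\,T(\p_t,\zeta)\le\int_{t=s}\psi\,T(\p_t,\zeta)+\iint_{s\le t\le1}\psi'\,T(L,\zeta)+o(1).
\]
Expansion in the null frame shows that
\[
u_-^{-1}T(L,\zeta)\ls\sigma^{-1}|D_\zeta\phi|^2+u_-^{1/2}t^{-3/2}e+(u_-s)^{-1/2}T(L,\p_t).
\]
On the support of $\psi'$ we have $u_-\le s$, and each of these three terms has integral $O(E)$. This follows respectively from \eqref{mor}, from the energy bound, and from the flux bound on the cones $u_-=\text{const}$. Choosing $\vartheta$ small, we find $\gamma'<1$ and $c'>0$ such that
\[
\int_{B_{\gamma's}}e(s)\ge c'\qquad\text{for all }s\in[\epsilon^{1/2},1].
\]

The number of dyadic intervals in $[\epsilon^{1/2},1]$ tends to infinity. On one of them, the spacetime integral in \eqref{mor} therefore tends to zero. We choose a time in it by the Hardy--Littlewood maximal inequality and rescale this time to $1$. This gives solutions with $\lambda_n\to0$, energy at most $\mathcal E_0+o(1)$ in the cone, and
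\begin{equation}\label{seq}
\int_{B_{\gamma'}}e(1)\ge c',\qquad\sup_{0<r<1/4}\frac1r\int_{1-r}^1\int_{B_t}|D_\zeta\phi|^2\to0 .
\end{equation}
Inside the cone, $\zeta$ converges to the unit vector along $t\p_t+x\cdot\nabla$.

\subsection{Extraction of a harmonic sphere}

Put $\eta_0=\eta/7$. If the energy on $\{1\}\times B_9$ is at most $\eta_0$, then \eqref{out} holds automatically.

\begin{lemma}\label{l5}
Consider solutions with $\lambda_n\to0$ and energy at most $\eta_0$ on $\{1\}\times B_9$. Suppose $D_{\zeta_n}\phi_n\to0$ in $L^2$ on the cone, where $\zeta_n$ converges smoothly to a timelike field $\zeta$. Then, in the gauges of Proposition \ref{p4}, a subsequence converges strongly in $H^1_{\rm loc}$ of the open cone to a weak wave map with $\zeta\phi=0$.
\end{lemma}

\begin{proof}
Along a subsequence, $\phi_n$ converges almost everywhere, and $\Phi_n\to\Phi$ weakly in $H^1$ and strongly in $L^2H^{2/3}$, locally in space. By Lemma \ref{l6}(a), $\Box\Phi_n$ is bounded in $L^2H^{-2/3}$. Integration by parts gives $\iint\psi\,Q(\Phi_n-\Phi,\Phi_n-\Phi)\to0$ for every test function $\psi$. Also $\zeta\Phi_n\to0$ in $L^2$. The quadratic form $Q(u,u)+C|\zeta u|^2$ is positive definite in $\p u$ for large $C$, so the convergence is strong. Since $f_n\to0$, the limit is a wave map.
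\end{proof}

Limits on overlapping cones fit together. Indeed, the transition functions satisfy $dg=g\A-\A'g$ with $\A,\A'\to0$ in $L^6$, and they are bounded because the action is proper. They subconverge to a constant cocycle, which is trivial on a simply connected region.

Return to \eqref{seq}. Let $r_n(x)$ be the largest $r\le(1-|x|)/2$ such that the disc $B(x,r)$ has energy at most $\eta_0$ at time $1$.

Suppose first that $r_n$ is bounded below on each compact subset of $B_1$. Lemma \ref{l5}, applied on small cones, gives a self-similar weak wave map of finite energy. It is nonconstant by \eqref{seq} and the local energy inequality. It is weakly harmonic on the hyperbolic plane, and hence smooth \cite{Hel}. But a smooth self-similar wave map of finite energy in the open cone, with compact target, is constant \cite{ST2}. So this case does not occur.

Otherwise, for some $\gamma''<1$, the minimum of $r_n(x)/(\gamma''-|x|)$ over $|x|<\gamma''$ tends to zero along a subsequence. Let $x_n$ attain it. Then $r_n(x)\ge r_n(x_n)/2$ for $|x-x_n|\le(\gamma''-|x_n|)/2$. Rescale by $r_n(x_n)$ about $(1,x_n)$. By \eqref{seq} and Lemma \ref{l5}, we obtain a weak wave map on a slab over all of $\R^2$, invariant under a constant timelike vector. Its energy lies between $\eta_0$ and $\mathcal E_0$.

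This limit is a Lorentz transform of a nonconstant harmonic map $\R^2\to M$ of finite energy, which extends to a harmonic sphere \cite{Hel,SU}. A harmonic sphere is conformal, so a Lorentz transformation can only increase its energy. The sphere thus has energy at most $\mathcal E_0$, contrary to assumption. This proves \eqref{decay} and Theorem \ref{t2}. \qed

\section{Discussion}\label{disc}

The $SU(2)$ generalization shares the global regularity of Yang--Mills theory, although it is critical. The reason is the negative curvature of $SL(2,\mathbb C)/SU(2)$. Theorem \ref{t2} gives the same conclusion for the theory \eqref{manin} built on the complexification of any compact semisimple group.

Is the threshold sharp? For a trivial gauge group and $M=S^2$ it is \cite{KST}. We have not constructed singular solutions with a nontrivial gauge field, and it would be interesting to do so for the third way theory.

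How do the global solutions behave for large times? Our argument is local and gives no decay. At large scales the effective coupling $\lambda$ grows, so the Chern--Simons field can no longer be treated as a perturbation.

\appendix
\section{Function spaces and null form estimates}\label{spaces}

In the appendices, $J$ denotes a time interval, $F$ and $G$ denote functions, and $L^2$ refers to spacetime. The operator $\Pi_l$ restricts to modulation $||\tau|-|\xi||\sim2^l$. The constant $\delta>0$ may decrease from line to line. We use the spaces $S$ and $N$ of Tataru and Tao, in the form given in \cite{ST1}. Their restrictions to $J$ are $S[J]$ and $N[J]$. They are translation invariant and have the following properties; see \cite[Prop.~2.3 and Sec.~5]{ST1} and \cite[Thm.~3 and Secs.~10--18]{Tao}.

\begin{enumerate}
\item[(S1)] $\n u_S^2=\n u_{L^\infty}^2+\sum\n{u_k}_S^2$ and $\n F_N^2=\sum\n{F_k}_N^2$. Multiplication by $1_J$ is bounded on $N$. For a partition into intervals, $\n u_S\ls\sum_i\n u_{S[J_i]}$ and $\sum_i\n F_{N[J_i]}^2\ls\n F_N^2$.

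\item[(S2)] $\n{u_k}_S\ls\n{\p u_k(t_0)}_{L^2_x}+\n{\Box u_k}_N$. For $q>4$,
\begin{gather*}
\n{\p u_k}_{L^\infty L^2}+2^{k/q-k}\n{\p u_k}_{L^qL^\infty}+\sup_l2^{l/2}\n{\Pi_l\p u_k}_{L^2}\ls\n{u_k}_S,\\
\sup_l2^{-l/2}\n{\Pi_lF_k}_{L^2}\ls\n{F_k}_N\ls\min\Big(\n{F_k}_{L^1L^2},\ \sum_l2^{-l/2}\n{\Pi_lF_k}_{L^2}\Big),\\
\Big|\iint F_k\,\p u_k\Big|+2^k\Big|\iint F_ku_k\Big|\ls\n{F_k}_N\n{u_k}_S .
\end{gather*}

\item[(S3)] If $G$ has frequency $\ls2^k$, then $P_{k+O(1)}(G\,\cdot)$ is bounded by $C\n G_S$ on functions of frequency $\sim2^k$, in both $S$ and $N$. For factors of unit norm,
\[
\n{P_k(u_{k_1}v_{k_2})}_S\ls2^{k-\max k_i},\qquad\n{P_k(u_{k_1}F_{k_2})}_N\ls2^{-\delta(k-k_2)_+}.
\]

\item[(S4)] For factors of unit norm in $S$,
\begin{align*}
\n{P_kQ(u_{k_1},v_{k_2})}_{L^2}&\ls2^{\frac12\min k_i}2^{-(\frac12+\delta)(\max k_i-k)},\\
\n{P_kQ(u_{k_1},v_{k_2})}_N&\ls2^{-\delta(\max k_i-k)},\\
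\n{P_k(w_{k_0}Q(u_{k_1},v_{k_2}))}_N&\ls2^{-\delta(\max k_i-k)}2^{-\delta(k_0-\min(k_1,k_2))_+}.
\end{align*}

\item[(S5)] Fix $\delta_0\ll\delta$. An \emph{envelope} for $u$ is a sequence $c_k\ge\n{u_k}_S$ with $2^{-\delta_0(k-j)}c_k\le c_j\le4^{k-j}c_k$ for $j<k$. If $b$ is smooth, then $\n{b(u)}_S\le C$ and $\n{P_kb(u)}_S\le Cc_k$, with $C$ depending on $b$ and $\n u_S$.

\item[(S6)] For $l\le\min(k_1,k_2)+O(1)$,
\[
\n{P_k(u_{k_1}\Pi_lF_{k_2})}_N\ls2^{-\delta(\min(k_1,k_2)-l)}\n{u_{k_1}}_S\,2^{-l/2}\n{\Pi_lF_{k_2}}_{L^2}.
\]

\item[(S7)] $\n{P_{k+O(1)}(Gu_k)}_S\ls(\n G_{L^\infty}+\sup_j\n{G_j}_S)\n{u_k}_S$.
\end{enumerate}

Estimate (S7) is usually stated with $\n G_S$ on the right, so we recall why the proof in \cite{Tao} gives the supremum. Apart from mixed Lebesgue norms, the dyadic $S$ norm is a supremum over $l$ of norms of the part at modulation $\ls2^l$. For a given $l$, the part of $G$ with spacetime frequency $\ll2^l$ respects the modulation and angular localizations, and costs $\n G_{L^\infty}$. The rest is estimated in the stronger norm $\sum_{l'\le l+O(1)}2^{l'/2}\n{\Pi_{l'}\p\,\cdot}_{L^2}$. To this $G_j$ contributes $2^{-\delta|j-l|}\n{G_j}_S\n{u_k}_S$, by the dual of (S6) for $j\ge l-O(1)$ and by Bernstein's inequality for smaller $j$. On an interval, one first extends each $G_j$ by free waves cut off at time scale $2^{-j}$.

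Put $\n G_\Box=\sup_j2^{-j/2}\n{\Box G_j}_{L^2}$.

\begin{lemma}\label{l6}
(a) We have $\sup_j2^{-j/2}\n{P_j(GF)}_{L^2}\ls\n G_S\sup_j2^{-j/2}\n{F_j}_{L^2}$ and $\n{P_jQ(G,G')}_{L^2}\ls2^{j/2}\n G_S\n{G'}_S$. Consequently, products and smooth functions preserve boundedness of $\n\cdot_S+\n\cdot_\Box$.

Now suppose $\n{G_j}_S+\n{G_j}_\Box\le1$.

(b) For $j\le k+O(1)$, we have $\n{P_{k+O(1)}(\Box G_j\,u_k)}_N\ls2^{-\delta(k-j)}\n{u_k}_S$.

(c) For $j<k-10$, we can write $G_j=G_j'+G_j''$ with $\n{G_j'}_S+\n{G_j'}_\Box\ls1$, $\n{\p_tG_j'}_S\ls2^{(j+k)/2}$ and $\n{G_j''}_S\ls2^{(j-k)/2}$.
\end{lemma}

\begin{proof}
(a) For $F_{\le j+5}$, put $G$ in $L^\infty$. For $i>j+5$, Bernstein's inequality gives $\n{P_j(GF_i)}_{L^2}\ls2^{j-i}\n G_S\n{F_i}_{L^2}$. The second bound follows by summing (S4).

For (b) and (c), extend $G_j$ by free waves. This preserves both norms, by (S1) and (S2). In (b), $\Pi_{\ge j}\Box G_j$ is bounded in $N$, and (S3) applies. For $l<j$ we have $\n{\Pi_l\Box G_j}_{L^2}\ls2^{l/2}$. This piece contributes at most $\min(2^{-\delta(k-j)},2^{-\delta(j-l)})$, by (S3) and (S6), and we sum in $l$.

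In (c), let $G_j'$ be the part with time frequency $\ls2^k$. The bounds hold because, by (S2), the part with time frequency $2^l\gg2^j$ has $S$ norm $O(2^{(j-l)/2})$.
\end{proof}

For $v$ localized to one dyadic frequency, put $\n v_W=\n{\p v}_{L^\infty L^2}+\n{\Box v}_N$, so that $\n v_S\ls\n v_W$. Define
\[
\mu_J(G)=\sup\big\{\n{Q(G,v)}_{L^2(J\times\R^2)}:\ \n v_{W[J]}\le1\big\},
\]
where $v$ may have any dyadic frequency. By (S4), $\mu_J(G_j)\ls2^{j/2}\n{G_j}_{S[J]}$. The next lemma allows $\mu_J$ to be made small by subdividing time. Related gains were found by other methods in \cite{TaoInv,CH}, and part (b) is a variant of \cite[Prop.~3.4]{ST1}.

\begin{lemma}\label{l7}
(a) If $w$ is a free wave of frequency $\sim2^j$ and $J_1,\dots,J_n$ are disjoint, then
\[
\sum_i\mu_{J_i}(w)^2\ls n^{2/3}2^j\n{\p w}_{L^\infty L^2}^2 .
\]
(b) If $u,v$ have frequency $\sim1$, $\n u_W+\n v_W\le1$ and $\n{\p v}_{L^\infty}\le\varepsilon$, then $\n{Q(u,v)}_{L^2}\ls\varepsilon^{1/4}$.
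\end{lemma}

\begin{proof}
We allow $v$ to jump at finitely many times, with $\p v$ taken piecewise. Let $[v]^2$ be the sum of $\n{\p v}_{L^\infty L^2}^2$ and the supremum of $\int|Lv|^2$ over all light cones, where $L$ is the null generator. For a free wave, $[v]^2$ is controlled by the energy. Let $a(v)$ be the smaller of $\n{\p v}_{L^\infty L^2}$ and $\n{\p v}_{L^\infty}$. We claim that a free wave $w$ of frequency $\sim1$ and unit energy satisfies
\begin{equation}\label{tt}
\n{Q(w,v)}_{L^2}\ls a(v)^{1/3}[v]^{2/3}.
\end{equation}

Let $\mathcal T$ map the data of a half wave $w$ to $Q(w,v)$. The kernel of $\mathcal T\mathcal T^*$ is $\mathcal K^{\mu\nu}(z-z')\p_\mu v(z)\p_\nu v(z')$, where
\[
\mathcal K^{\mu\nu}(t,x)=\int e^{i(x\cdot\xi-t|\xi|)}\xi^\mu\xi^\nu p(\xi)\,d\xi,\qquad\xi^0=|\xi|,
\]
and $p$ is an annular cutoff. Divide time into windows of length $R\ge1$. Equal or adjacent windows contribute $O(Ra(v)^2)$ to $\n{\mathcal T\mathcal T^*}$, by H\"older's and Bernstein's inequalities. For $|t|\ge1$, stationary phase in the angle gives
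\[
|\mathcal K^{\mu\nu}X_\mu Y_\nu|\ls|t|^{-1/2}\langle|t|-|x|\rangle^{-2}\big(|X_L|+|t|^{-1/2}|X|\big)\big(|Y_L|+|t|^{-1/2}|Y|\big),
\]
where $X_L=X_0+\operatorname{sgn}(t)\,x_iX_i/|x|$. By Schur's test, the remaining windows contribute at most
\[
C\sup_z\int_{|t|\ge R}|t|^{-1/2}\langle|t|-|x|\rangle^{-2}\big(|(\p v)_L|^2+|t|^{-1}|\p v|^2\big)(z+(t,x))\,dx\,dt .
\]
Foliating by the cones $|t|-|x|=\text{const}$ bounds this by $CR^{-1/2}[v]^2$. Optimizing $R$ proves \eqref{tt}.

Next let $\n v_W\le1$. By (S1), for each $b\ge0$ time can be split into $O(4^b)$ intervals on which $\n{\Box v}_N\le2^{-b}$. On each of these, $v$ is within $O(2^{-b})$ of a free wave in the energy norm. Taking differences gives $v=\sum_bv^b$, where $v^b$ consists of $O(4^b)$ free pieces of energy norm $O(2^{-b})$. Thus $[v^b]\ls1$ and $a(v^b)\ls2^{-b}$.

For (a), scale to $j=0$. Choose a unit vector of $W[J_i]$ for each $i$, and concatenate their decompositions. Then $[v^b]\ls n^{1/2}$ and $a(v^b)\ls2^{-b}$, and we sum \eqref{tt} in $b$.

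For (b), decompose $u=\sum_au^a$ in the same way. Applied piece by piece, \eqref{tt} holds with $u^a$ in place of $w$. By symmetry, $\n{Q(u^a,v^b)}_{L^2}\ls2^{-\max(a,b)/3}$. Choose $B$ with $2^{-B}\sim\varepsilon$. The terms with $\max(a,b)>B$ add up to $O(B\varepsilon^{1/3})$. For the others, $v'=\sum_{b\le B}v^b$ satisfies $a(v')\ls\varepsilon$ and $[v']\ls B$. They contribute $O(B^{5/3}\varepsilon^{1/3})$.
\end{proof}

We use (S1) and Lemma \ref{l7}(a) through the following \emph{subdivision principle}. Let $\omega(J)$ be increasing in $J$ and tend to zero uniformly with $|J|$. Suppose $\sum_{i\le n}\omega(J_i)\le Cn^{2/3}$ for disjoint intervals. Then at most $(C/\eta)^3$ disjoint intervals have $\omega>\eta$. A greedy choice therefore partitions $I$ into $O_{C,\eta}(1)$ intervals with $\omega\le\eta$.

\section{Wave maps with a forcing term}\label{forced}

We prove Theorem \ref{t3}. The renormalization comes from \cite{Tao}, the large frequency gap and the subdivision of the $S$ norm from \cite{ST1}, and the induction over frequency blocks of small energy from \cite{KS}. Lemma \ref{l7} lets us combine these without comparing $\Phi$ to an exact wave map.

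By (S1) and (S2), a slight enlargement of the interval changes $\n\Phi_S$ to at most $C(\n\Phi_S+\sqrt E+1)$. So we may assume $\n\Phi_S\le\Theta$, provided that the final constants depend only on $E$. We use a large integer $m$. The symbol $o(1)$ denotes a quantity that can be made as small as we wish, for given $E$ and $\Theta$, by choosing first $m$ large and then $\varepsilon$ small. Let $c_k$ be the least envelope for $\Phi$, so that $\sum4^{sk}c_k^2\ls\sum4^{sk}\n{\Phi_k}_S^2<\infty$ for $s=0,1$. Lemma \ref{l6}(a) gives $\n\Phi_\Box\ls_\Theta1$.

\step{Step 1: the paradifferential equation.} Extend $\Gamma^a_{bc}$ smoothly to $\R^d$, symmetric in $b,c$ and normal to $\bar M$ in the index $a$. Put $\mathsf b^a_{bc}=\Gamma^b_{ac}-\Gamma^a_{bc}$, which is antisymmetric in $a,b$. For fixed $k$ let $\beta=\mathsf b(\Phi_{<k})$, and define $g_k$ by
\begin{equation}\label{para}
\Box\Phi_k=2\Omega^\mu\p_\mu\Phi_k+g_k,\qquad(\Omega_\mu)^a_b=(\beta_{<k-m})^a_{bc}\,\p_\mu\Phi^c_{<k-2m}.
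\end{equation}
We claim that, up to an error $O_\Theta(2^{-\delta m}c_k)$ in $N$,
\begin{equation}\label{gk}
g_k=f_k-\sum_{|k_1-k|,|k_2-k|\le2m}P_k\big(\Gamma(\Phi)Q(\Phi_{k_1},\Phi_{k_2})\big).
\end{equation}

Write $\Gamma$ for $\Gamma(\Phi)$, and expand $P_k(\Gamma Q(\Phi_{k_1},\Phi_{k_2}))$ with $k_1\le k_2$. In each term, the factor of highest frequency supplies $c_k$, by (S5). If $k_1\ge k-2m$ and $k_2>k+2m$, we use (S3) and the bilinear estimate for $\Gamma_{<k-10}$, and the trilinear estimate for the rest of $\Gamma$. These terms sum to an error. If $k_1<k-2m$, the terms containing $\Gamma_{\ge k-m}$ sum to an error by the trilinear estimate.

Apart from the sum in \eqref{gk}, there remains $-2P_k(\Gamma_{<k-m}Q(\Phi_{<k-2m},\Phi))$. Moving $P_k$ onto the last factor produces an average of translated products in which $2^{-k}\nabla$ falls on a low frequency factor. This is an error. Indeed, on $\Phi_j$ we gain $2^{j-k}$, and for $\Gamma$ we use the following consequence of the trilinear estimate:
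\begin{equation}\label{star}
\n{G_i}_S\ls2^{i-k}\quad\Longrightarrow\quad\sum_{i<k-m}\n{G_iQ(\Phi_{<k-2m},v_k)}_N\ls_\Theta2^{-\delta m}\n{v_k}_S .
\end{equation}

Next multiply the identity $P_k(\Gamma^b_{ac}\p_\mu\Phi^b)=0$ by $\p^\mu\Phi^c_{<k-2m}$. The same estimates show that $(\Gamma^b_{ac})_{<k-m}Q(\Phi^c_{<k-2m},\Phi^b_k)$ is an error. This gives the claim with $\mathsf b(\Phi)$ in place of $\beta$. Finally, $\mathsf b(\Phi)-\beta=H\Phi_{\ge k}$ with $\n H_S\ls_\Theta1$. By (S3), its piece at frequency $2^i$, $i<k-m$, is $O_\Theta(2^{i-k})$, so \eqref{star} applies again. In particular, $\n{g_k}_N\ls_{\Theta,m}1$.

\step{Step 2: renormalization.} Fix $k$ and $J\subset I$, and suppose $\n{\Phi_{<k}}_{S[J]}+\n\Phi_\Box\le\Lambda$. In this step norms are taken on $J$, and constants depend only on $E$ and $\Lambda$. Let $d_j$ be the least envelope for $\Phi_{<k}$ whose consecutive ratios are at most $2^{\delta_0}$ in both directions. Then $\sum d_j^2\ls1$. Define
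\[
B_j=\beta_{<j-10}\Phi_j,\qquad U_{j+1}=U_j(1-B_j),\qquad U_{-\infty}=1,\qquad U=U_{k-2m},\qquad u_k=U\Phi_k .
\]
The matrices $B_j$ are antisymmetric, and $\sum_j\n{B_j(t)}_{L^\infty}^2\ls E$. Hence every partial product has norm $O_E(1)$ and an inverse of norm at most $1$. By Bernstein's inequality, $\n{\p U_j}_{L^\infty}\ls_E2^j$, and therefore
\begin{equation}\label{uen}
\n{\p u_k}_{L^\infty L^2}\ls_E\n{\p\Phi_k}_{L^\infty L^2}.
\end{equation}

The matrix $U_j$ has frequency $\ls2^j$, and (S3) gives $\n{P_iU_j}_S\ls\sum_{j'<j}2^{-|i-j'|}d_{j'}\n{U_{j'}}_S$. Thus $\n{U_j}_S^2\ls1+\sum_{j'<j}d_{j'}^2\n{U_{j'}}_S^2$. Gronwall's inequality gives $\n{U_j}_S\ls1$ and $\n{P_iU_j}_S\ls d_i$.

Iterating $\Box U_{j+1}=\Box U_j(1-B_j)-2Q(U_j,B_j)-U_j\Box B_j$ gives $\n{\Box U_j}_{L^2}\ls2^{j/2}$. By (S4) and Bernstein's inequality, $\n{P_i\Box(U_jB_j)}_{L^2}\ls2^{i/2}2^{-\delta|i-j|}$, so $\n{U_j}_\Box\ls1$. By (S5) and Lemma \ref{l6}(a), $U^{-1}$ obeys the same bounds. In particular $\n{\Phi_k}_S\ls\n{u_k}_W$.

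From \eqref{para},
\[
\Box u_k=Ug_k+\Box U\,\Phi_k+2(U\Omega^\mu+\p^\mu U)\p_\mu\Phi_k .
\]
The second term is $O(2^{-\delta m}\n{\Phi_k}_S)$ in $N$, by Lemma \ref{l6}(b). For the third, write $B_{\le j}=\sum_{i\le j}B_i$. The definitions and a telescoping sum give
\begin{align*}
\Omega-\p B_{<k-2m}&=\sum_{j<k-m}\beta_j\,\p\Phi_{\le\min(j+10,\,k-2m-1)}-\sum_{j<k-2m}\p\beta_{<j-10}\,\Phi_j,\\
U\p B_{<k-2m}+\p U&=-\sum_{j<k-2m}\big(U_jB_j\,\p B_{\le j}+\p U_j\,B_j\big).
\end{align*}
Up to low frequency multipliers bounded in $S$, the third term is therefore a sum over $j<k-m$ of expressions $X_jQ(Y_j,\Phi_k)$. Here $X_j$ has frequency $\sim2^j$ and $\n{X_j}_S\ls d_j$. The factor $Y_j$ has frequency $\ls2^j$, satisfies $\n{P_iY_j}_S\ls d_i$, and is $U_j$ or a low frequency part of $\Phi$, $\beta$ or $B$. The trilinear estimate bounds each expression by $d_j^2\n{\Phi_k}_S$, so
\begin{equation}\label{crude}
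\n{\Box u_k}_N\ls\n{g_k}_N+\n{\Phi_k}_S .
\end{equation}

We need a sharper bound. Put $\nu_j=2^{-j/2}\mu_J(\Phi_j)$ and $\nu^2=\sum_{j<k}\nu_j^2$. We claim that for every $\eta>0$,
\begin{equation}\label{sharp}
\n{\Box u_k}_N\ls\n{g_k}_N+\big(\eta+C_\eta(\nu+2^{-\delta m})\big)\n{u_k}_W .
\end{equation}
By the trilinear estimate, $P_{\le j-m'}Y_j$ contributes $O(2^{-\delta m'}d_j^2\n{\Phi_k}_S)$. Let $Y=P_{>j-m'}Y_j$ and $F=1_JQ(Y,\Phi_k)$, so that $\n F_N\ls_{m'}d_j\n{\Phi_k}_S$. Apply (S6) to $\Pi_{<j-m''}F$, and (S2), (S3) to the rest. Choosing first $m'$ and then $m''$ large, we get
\[
\n{X_jQ(Y_j,\Phi_k)}_N\ls\eta d_j^2\n{\Phi_k}_S+C_\eta d_j2^{-j/2}\n F_{L^2}.
\]
For each component of $Y$ we have $UQ(Y,\Phi_k)=Q(Y,u_k)-Q(Y,U)\Phi_k$. By (S4) and Bernstein's inequality, $\n{Q(Y,U)}_{L^2L^\infty}\ls2^{j/2}2^{k-m}d_j$. Since $\mu_J$ is translation invariant, it follows that
\[
\n F_{L^2}\ls\big(\mu_J(Y_j)+2^{j/2}2^{-m}d_j\big)\n{u_k}_W .
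\]

To prove \eqref{sharp}, it remains to bound the $\ell^2$ norm of $2^{-j/2}\mu_J(Y_j)$ by $\eta'+C_{\eta'}\nu$, for any $\eta'>0$. For the low frequency parts of $\Phi$ this is Young's inequality. For $\beta_{<j-10}$, put $j'=\min(k,j+R)$. By the chain rule, $\mu_J(\mathsf b(\Phi_{<j'}))\ls\sum_{i<j'}2^{i/2}\nu_i$. As in Step 1, $\n{P_i(\beta-\mathsf b(\Phi_{<j'}))}_S\ls2^{i-j}2^{-R/2}d_j$ for $i<j-10$, and we take $R$ large. The other two cases follow from the pointwise bounds
\[
|Q(B_i,v)|\ls|Q(\Phi_i,v)|+|Q(\beta_{<i-10},v)|,\qquad|Q(U_j,v)|\ls\sum_{i<j}|Q(B_i,v)| .
\]

\step{Step 3: consequences of energy dispersion.} First, uniformly in $k_1$ and $k_2$,
\begin{equation}\label{edq}
2^{-\max(k_1,k_2)/2}\n{Q(\Phi_{k_1},\Phi_{k_2})}_{L^2}\to0\qquad(\varepsilon\to0).
\end{equation}
By (S4), it suffices to consider bounded $|k_1-k_2|$, and we scale both frequencies to $1$. Apply Step 2 with the fixed gap $m=20$. By \eqref{uen} and \eqref{crude}, $\n{u_{k_i}}_W\ls_\Theta1$. Also $\n{\p u_{k_i}}_{L^\infty}\ls_E\varepsilon$, so Lemma \ref{l7}(b) applies to $Q(u_{k_1},u_{k_2})$. Terms in which a derivative falls on a matrix $U$ contain an undifferentiated factor $\Phi_{k_i}=O(\varepsilon)$, and are small by (S4). Inverting the matrices gives \eqref{edq}. With (S4) and Lemma \ref{l6}(a), it follows that $\n\Phi_\Box\to0$ as $\varepsilon\to0$.

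Second, $\n{P_{k'}Q(\Phi_{k_1},\Phi_{k_2})}_N\to0$ as $\varepsilon\to0$, uniformly in $k'$ and in $|k_1-k_2|\le4m$. By (S4) we may take all three frequencies comparable to $1$. Extend $u=\Phi_{k_1}$ and $v=\Phi_{k_2}$ by free waves, cut off at distance $R$ from $I$. The $S$ norms stay bounded. Outside $I$, the $L^2$ norms of $\Box u$ and $\Box v$ are $O_E(R^{-1/2})$, and that of $Q(u,v)$ is $O_E(R^C\varepsilon)$. For $R$ a small negative power of $\varepsilon$, the functions $\Box u$, $\Box v$, $Q(u,v)$ and $\Box(uv)$ are all small in $L^2(\R^{1+2})$. Now use
\[
2Q(u,v)=\Box(uv)-u\Box v-v\Box u .
\]
For fixed $l_0$, the parts of $\Box(uv)$, $\Box u$ and $\Box v$ with modulation above $2^{-l_0}$ are small in $N$, by (S2). The other parts contribute $O_{\Theta,m}(2^{-\delta l_0})$. For $u\Box v$ and $v\Box u$ this is (S6). For $\Box(uv)$ it follows from the bound $\n{P_{k'}\Pi_l(uv)}_{L^2}\ls2^{\delta l-l/2}\n u_S\n v_S$, which is dual to (S6).

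The null forms in \eqref{gk} are also $O_m(c_k^2)$ in $N$. Taking the geometric mean of the two bounds and using (S3), we conclude that
\begin{equation}\label{gsmall}
\n{g_k}_N\le\n{f_k}_N+o(1)c_k .
\end{equation}

\step{Step 4: dyadic energy conservation.} We claim that on every $J\subset I$,
\begin{equation}\label{flux}
\Big|\iint\Omega^\mu\p_\mu\Phi_k\cdot\p_t\Phi_k\Big|\ls_\Theta2^{-\delta m}c_k^2 .
\end{equation}
Split $\Omega$ into terms $G\p\Phi_j$ indexed by $j\le i<k-m$, where $G=\beta_i$ if $i>j$, and $G=\beta_{\le j}$ if $i=j$. By (S2)--(S4), each contributes $O_\Theta(2^{-\delta(i-j)}c_k^2)$. It suffices to show that it is also $O_\Theta(2^{-\delta(k-i)}c_k^2)$, since the geometric mean of the two bounds is summable.

Apply Lemma \ref{l6}(c) to $\Phi_j$ and to the dyadic pieces of $G$. With an error $O_\Theta(2^{(i-k)/2}c_k^2)$, we may replace $G\p\Phi_j$ by the antisymmetric matrix $\omega=G'\p\Phi_j'$. Antisymmetry gives
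\begin{align*}
2\omega^\mu\p_\mu\Phi_k\cdot\p_t\Phi_k={}&(\p_t\omega^\mu)\Phi_k\cdot\p_\mu\Phi_k-(\p_\mu\omega^\mu)\Phi_k\cdot\p_t\Phi_k\\
&+\p_\mu(\omega^\mu\Phi_k\cdot\p_t\Phi_k)-\p_t(\omega^\mu\Phi_k\cdot\p_\mu\Phi_k).
\end{align*}
The boundary terms are $O_\Theta(2^{j-k}c_k^2)$. In the first term, $\p_tG'Q(\Phi_j',\Phi_k)+G'Q(\p_t\Phi_j',\Phi_k)$ is $O_\Theta(2^{(i+k)/2}c_k)$ in $N$, and pairing with $\Phi_k$ gives a factor $2^{-k}c_k$. In the second term, $(Q(G',\Phi_j')+G'\Box\Phi_j')\Phi_k$ is $O_\Theta(2^{-\delta(k-i)}c_k)$ in $N$, by the trilinear estimate and Lemma \ref{l6}(b). This proves \eqref{flux}.

Put $a_k=\n{\p\Phi_k}_{L^\infty L^2}+\n{g_k}_N$, with norms on $I$. The energy identity for \eqref{para}, together with \eqref{gsmall} and \eqref{flux}, gives
\begin{equation}\label{ak}
a_k\ls\n{\p\Phi_k(t_0)}_{L^2_x}+\n{f_k}_N+(\n{f_k}_Nc_k)^{1/2}+o(1)c_k .
\end{equation}
In particular $\sum a_k^2\ls E+1$, with a constant independent of $\Theta$. We may also assume $\n\Phi_\Box\le1$.

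\step{Step 5: subdivision.} There is $\Lambda_0=\Lambda_0(E)$ with the following property. Suppose $\sum_{k<K}\n{\Phi_k}_{S[I]}^2\le\Lambda^2$, and let $\gamma>0$. If the quantities $o(1)$ are small enough in terms of $\Lambda$ and $\gamma$, then $I$ splits into $O_{E,\Lambda,\gamma}(1)$ intervals $J$ on which
\begin{equation}\label{sub}
\sum_{k<K}\nu_k^2\le\gamma^2,\qquad\sum_{k<K}\n{\Phi_k}_{S[J]}^2\le\Lambda_0^2 .
\end{equation}

By \eqref{uen} and \eqref{crude}, $\sum_{k<K}\n{u_k}_{W[I]}^2\ls_{E,\Lambda}1$. Subdivide so that $\sum_{k<K}\n{\Box u_k}_{N[J]}^2$ is small. On each interval, $u_k$ is then a free wave $w_k$ of energy norm $O_E(a_k)$, plus a remainder that is small in $\ell^2S$. Using Lemma \ref{l7}(a), subdivide again so that $\sum_{k<K}2^{-k}\mu_J(w_k)^2$ is small. The identity $UQ(\Phi_k,v)=Q(u_k,v)-Q(U,v)\Phi_k$ and (S4) give
\[
\nu_k\le2^{-k/2}\mu_J(u_k)+O_{E,\Lambda}(2^{-m}a_k).
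\]
This proves the first bound in \eqref{sub}.

For the second, write $\Phi_k=\tilde P_k(U^{-1}u_k)$, where $\tilde P_k$ is a slightly wider projection. Let $d_j$ be the slowly varying envelope of $\Phi_{<K}$ on $I$. Although $U$ depends on $k$, we have $\n{P_jU^{-1}}_{S[I]}\le C_1d_j$ for all $k<K$, with $C_1=C_1(E,\Lambda)$. The set $\Sigma=\{j:C_1d_j>1\}$ has $O_{E,\Lambda}(1)$ elements.

Moreover $\n{P_jU^{-1}}_{L^\infty}=o(1)$. To see this, put $j'=\min(j+R,k-2m)$. Then $\n{\nabla U_{j'}^{-1}}_{L^\infty}\ls_E2^{j+R}\varepsilon$ and $\n{U^{-1}-U_{j'}^{-1}}_{L^\infty L^2}\ls_E2^{-j-R}$, and we take $R$ large.

Consequently $U^{-1}-\sum_{j\in\Sigma}P_jU^{-1}$ is $O(1)$ in $L^\infty$, and its dyadic pieces are $O(1)$ in $S$. By (S7),
\[
\n{\Phi_k}_{S[J]}\ls\n{u_k}_{S[J]}+\sum_{j\in\Sigma}\n{w_{jk}}_{S[J]},\qquad w_{jk}=\tilde P_k\big((P_jU^{-1})u_k\big),
\]
with an absolute constant. The first term has $\ell^2$ norm $O_E(1)$, by the subdivision already made. Next, $\n{\p w_{jk}}_{L^\infty L^2}=o(1)a_k$. By (S3), (S4) and Lemma \ref{l6}(b), $\n{\Box w_{jk}}_{N[I]}\ls_{E,\Lambda}\n{u_k}_{W[I]}$. A final subdivision makes $|\Sigma|\sum_{j,k}\n{\Box w_{jk}}_{N[J]}^2\le1$, and (S2) gives the second bound in \eqref{sub}.

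\step{Step 6: induction on frequency.} Let $J$ satisfy \eqref{sub} with $\gamma\le1$. Let $k\ge K$, and suppose
\begin{equation}\label{block}
\sum_{K\le j<k}\n{\Phi_j}_{S[J]}^2\le\gamma^2 .
\end{equation}
Then Step 2 applies on $J$ with constants depending only on $E$, and $\nu\ls\gamma$. Fix $\eta$ and then $\gamma$, depending only on $E$, so that the last term of \eqref{sharp} can be absorbed. With \eqref{uen}, this gives
\begin{equation}\label{gain}
\n{\Phi_k}_{S[J]}\le C_2a_k,\qquad C_2=C_2(E).
\end{equation}
Let $K'\in[K,\infty]$ be maximal with $C_2^2\sum_{K\le j<K'}a_j^2\le\gamma^2$. By induction on $k$, both \eqref{block} and \eqref{gain} hold for $K\le k\le K'$. Summing over the intervals $J$ gives $\n{\Phi_k}_{S[I]}\ls_{E,\Lambda}a_k$ for these $k$.

If $K'$ is finite, then $\sum_{K\le j\le K'}a_j^2>\gamma^2/C_2^2$, and we repeat Steps 5 and 6 with $K'+1$ in place of $K$. Since $\sum a_k^2\ls E+1$, the process ends after $O_E(1)$ rounds. It can start with $\Lambda=1$ at any sufficiently negative $K$. All the values of $\Lambda$ that occur are bounded in terms of $E$, so a single choice of $m$ and $\varepsilon$ serves throughout. Hence
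\[
\n{\Phi_k}_{S[I]}\ls_Ea_k\qquad\text{for all }k .
\]
Insert \eqref{ak}, take the $\ell^2$ norm with weight $2^{sk}$, and absorb the terms containing $c_k$. For $s=0$ this closes the bootstrap assumption $\n\Phi_S\le\Theta$, and for $s=0,1$ it is the estimate of Theorem \ref{t3}. \qed

\end{document}
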